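\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[british]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\In}{\subseteq}

\title{Triangle decompositions of random graphs at the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Yuster's conjecture on triangle decompositions of random regular graphs. There is a constant $C$ such that a random $d$-regular graph on $n$ vertices with $d\ge C\sqrt{n\log n}$ has, with high probability, a triangle decomposition whenever the divisibility conditions hold. We also show that for $p\ge C\sqrt{(\log n)/n}$ all but $n+O(1)$ edges of $G_{n,p}$ can be covered by edge-disjoint triangles. This proves a second conjecture of Yuster up to the value of $C$. The proof uses no absorbers of bounded size. Instead, entropy shows that a random family of triangles can be rearranged so as to absorb most of a given leftover.
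\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A \emph{triangle packing} of a graph $G$ is a set of edge-disjoint triangles in $G$. The uncovered edges form its \emph{leave}, and a packing with empty leave is a \emph{triangle decomposition}. We call $G$ \emph{divisible} if its degrees are even and its number of edges is a multiple of three. Every graph with a triangle decomposition is divisible.

Kirkman~\cite{Ki} proved the converse for complete graphs, and Wilson~\cite{W} extended this from triangles to arbitrary fixed graphs. Keevash~\cite{Ke} proved the existence of designs in quasirandom hypergraphs. Glock, K\"uhn, Lo and Osthus~\cite{GKLO} then showed that divisibility suffices for decomposing a quasirandom hypergraph of constant density into copies of any fixed hypergraph. So for dense random hosts, divisibility is the only obstruction.

In a sparse host there is a second obstruction, since an edge may lie in no triangle. In random graphs such edges disappear when the degrees reach order $\sqrt{n\log n}$. In 2007, Yuster~\cite{Y} conjectured that nothing else goes wrong. Write $G_{n,d}$ for the uniformly random $d$-regular graph and $G_{n,p}$ for the binomial random graph. We state the conjectures as in~\cite{DKP}.

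\begin{conj}[\cite{Y}]\label{conj:reg}
If $d/\sqrt{n\log n}\to\infty$, $d$ is even and $3\mid dn$, then whp $G_{n,d}$ has a triangle decomposition.
\end{conj}

\begin{conj}[\cite{Y}]\label{conj:bin}
If $\eps>0$ and $p\ge(1+\eps)\sqrt{(\log n)/n}$, then whp $G_{n,p}$ has a triangle packing whose leave has at most $3n$ edges.
\end{conj}

Keevash's theorem gives Conjecture~\ref{conj:reg} for $d\ge n^{1-c}$, where $c>0$ is small. The closest earlier result is due to Delcourt, Kelly and Postle, who used refined absorption.

\begin{theorem}[\cite{DKP}]\label{thm:DKP}
Let $\beta>0$. If $d\ge n^{2/3+\beta}$ is even and $3\mid dn$, then whp $G_{n,d}$ has a triangle decomposition. If $p\ge n^{-1/3+\beta}$, then whp $G_{n,p}$ has a triangle packing whose leave has at most $n+O(1)$ edges.
\end{theorem}

They conjecture that the density of their absorbers is optimal among absorbers of bounded size. For the fractional relaxation more is known, see Mahabaduge and Simkin~\cite{MS}, Joos and Smith~\cite{JS} and Tran~\cite{Tr}. In particular, fractional decompositions of $G_{n,p}$ exist once $p\ge C\sqrt{(\log n)/n}$.

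\subsection{Decompositions at the threshold}
Our first result implies Conjecture~\ref{conj:reg}.

\begin{theorem}\label{thm:reg}
There is a constant $C$ such that the following holds. If $C\sqrt{n\log n}\le d<n$, $d$ is even and $3\mid dn$, then whp $G_{n,d}$ has a triangle decomposition.
\end{theorem}

Our second result gives Conjecture~\ref{conj:bin} with $C$ in place of $1+\eps$.

\begin{theorem}\label{thm:bin}
There is a constant $C$ such that the following holds. If $p\ge C\sqrt{(\log n)/n}$, then whp $G_{n,p}$ has a triangle packing whose leave has at most $n+O(1)$ edges. If also $p\le n^{-0.3}$, then whp the smallest leave has $(1/4+o(1))n$ edges.
\end{theorem}

The order of $p$ cannot be improved: when $np^2=(\log n)/3$, whp $n^{7/6-o(1)}$ edges lie in no triangle. Our constant $C$ is large, and the constant $1+\eps$ in Conjecture~\ref{conj:bin} remains open. We use Theorem~\ref{thm:DKP} only for $d>n^{0.7}$ and $p>n^{-0.3}$.

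\subsection{Outline of the paper}
As in other absorption proofs, we set aside a packing $\cT$, cover almost all of the remaining graph by the nibble, and use $\cT$ to deal with the leave $L$. In Section~\ref{sec:reserve} we show that $\cT$ is still random once $L$ is known. In effect, we can draw independent uniform triangles from $\cT$, up to a certain budget. The proof combines switchings, as in~\cite{DFRS}, with a sequential coupling in the style of Riordan~\cite{Ri}.

The main idea is in Section~\ref{sec:entropy}. The union of a large constant times $n^{3/2}$ random triangles has very many decompositions, simply because there are many more such families than graphs. It follows that almost every triangle of the union belongs to some decomposition. Now take a hexagon of $L$, and add three imaginary chords which split it into three outer triangles and a central one. If the hexagon is random enough, the outer triangles look like further members of the random family. So some decomposition uses the central triangle. Deleting this triangle removes the chords, and the hexagon has been absorbed.

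Several ingredients here are borrowed. The step from many solutions to nearly uniform marginals follows Johansson, Kahn and Vu~\cite{JKV}, and our upper bound on the number of decompositions is a variant of the entropy bound of Linial and Luria~\cite{LL}. We also resample a planted object from its conditional distribution, as Mossel, Niles-Weed, Sun and Zadik do in~\cite{MNSZ}.

In Section~\ref{sec:reduction} we turn this idea into the Reduction lemma, which shrinks an arbitrary sparse leave by a large constant factor. We need about $\log n$ applications, but $\cT$ has only about $n^{3/2}\sqrt{\log n}$ triangles. So most applications use only triangles which meet a given set of about $n/\log n$ vertices. Then $n^{3/2}/\sqrt{\log n}$ triangles suffice for each of them. In Section~\ref{sec:degree} we show how to keep the degrees of the leave small, and in Section~\ref{sec:main} we prove the theorems.

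\section{Notation and tools}\label{sec:tools}

Let $V:=[n]$. We identify a graph with its edge set, and write $\Delta(G)$ for its maximum degree and $\Phi(G)$ for its number of triangle decompositions. The \emph{codegree} of two vertices is their number of common neighbours. Logarithms are natural, and \emph{whp} means with probability tending to $1$ as $n\to\infty$. A statement with $x\ll y$ holds whenever $x$ is small enough in terms of $y$.

We use Chernoff's bound freely, also for indicator variables which are revealed one at a time and whose conditional probabilities are suitably bounded. We need three further results.

\begin{lemma}[see {\cite[Corollary 1.4]{Wa}}]\label{lem:conc}
Let $f$ depend on $M$ independent Bernoulli variables with mean $\sigma$, and suppose that changing one variable changes $f$ by at most $c$. Then
$$\pr(|f-\ex f|\ge\lambda)\le 2\exp\big(-\lambda^2/(2c^2M\sigma+2c\lambda)\big).$$
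\end{lemma}

\begin{theorem}[Pippenger, see {\cite[Section 4.7]{AS}}]\label{thm:pip}
Let $1/\Delta\ll\gamma\ll\mu$. Suppose that a linear $3$-uniform hypergraph has maximum degree at most $2\Delta$, and that all but a $\gamma$-fraction of its vertices have degree $(1\pm\gamma)\Delta$. Then it has a matching covering all but a $\mu$-fraction of its vertices.
\end{theorem}

\begin{theorem}[\cite{DFRS}]\label{thm:sandwich}
If $d/\log n\to\infty$ and $d=o(n)$, then for some $p=(1-o(1))d/n$ there is a coupling in which whp $G_{n,p}\In G_{n,d}$.
\end{theorem}

A \emph{Poisson process of intensity $\lambda$} on a finite set $\Omega$ is a multiset $\Pi$ with independent Poisson multiplicities of mean $\lambda$. Mecke's formula~\cite[Theorem 4.4]{LP} states that for $f\ge0$,
\begin{equation}\label{eq:mecke}
\ex\sum_{T_1,\dots,T_s}f(\Pi,T_1,\dots,T_s)=\lambda^s\sum_{(T_1,\dots,T_s)\in\Omega^s}\ex f(\Pi+T_1+\dots+T_s,T_1,\dots,T_s),
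\end{equation}
where the first sum is over sequences of distinct members of $\Pi$.

We write $H$ for Shannon entropy. If $Y$ is a random list of at most $n^{O(1)}$ entries, each with $n^{O(1)}$ possible values, then
\begin{equation}\label{eq:list}
H(Y)=O\big((1+\ex|Y|)\log n\big).
\end{equation}

\section{The reserve}\label{sec:reserve}

From now on we assume that
$$1/n\ll 1/C\ll\eps\ll\mu_0\ll1,\qquad C\sqrt{n\log n}\le d\le n^{0.7},\qquad D:=d^2/n.$$
A graph on $V$ is \emph{typical} if all its degrees are $(1\pm\eps)d$ and all its codegrees are $(1\pm\eps)D$. A random graph $G$ on $V$ is \emph{admissible} if it is whp typical and, given its degree sequence, is uniformly distributed.

\subsection{Choosing the reserve}
\emph{Activate} each triangle of $G$ independently with probability $1/D$. Let $\cT$ consist of the activated triangles which share no edge with another activated triangle. Let $G'$ be the leave of $\cT$. Both main theorems follow from the next statement, which we prove in Section~\ref{sec:main}.

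\begin{theorem}\label{thm:main}
Let $G$ be admissible. Let $J\In G'$ be determined by $G'$, and suppose that whp $|J|\le n$ and $G'-J$ is divisible. Then whp $G-J$ has a triangle decomposition.
\end{theorem}

\begin{lemma}[Reserve lemma]\label{lem:reserve}
If $G$ is a fixed typical graph, then whp the following hold.
\begin{enumerate}[label={\rm(R\arabic*)}]
\item Every vertex lies in at least $d/100$ triangles of $\cT$.
\item $G'$ has a triangle packing whose leave has at most $\mu_0nd/2$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing one activation changes $\cT$ by at most four triangles. If $j\le5$, then $j$ given edge-disjoint triangles all lie in $\cT$ with probability $(1\pm O(\eps))(\eul^{-3}/D)^j$. So the number of triangles of $\cT$ at a given vertex has mean at least $d/50$. It depends on $O(dD^2)$ activations. Since $d/D\ge n^{0.3}$, Lemma~\ref{lem:conc} gives (R1).

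Now fix $j\le5$ distinct edges, and sum over the choices of a triangle through each. There are $(1\pm O(\eps))D^j$ edge-disjoint choices. Choices in which two of the edges use the same triangle contribute $O(1/D)$. So all $j$ edges are covered by $\cT$ with probability $(1\pm O(\eps))\eul^{-3j}$. By inclusion--exclusion, they all lie in $G'$ with probability $(1\pm O(\eps))\beta^j$, where $\beta:=1-\eul^{-3}$.

Let $Y_e$ be the number of triangles of $G'$ containing $e$. The last estimate gives
$$\ex\sum_{e\in G'}(Y_e-\beta^2D)^2=O(\eps D^2|G|).$$
Also, whp $|G'|\ge|G|/2$ by Lemma~\ref{lem:conc}. By Markov's inequality, with probability at least $1/2$ we can apply Theorem~\ref{thm:pip} to the hypergraph of triangles on the edges of $G'$. This gives a leave with at most $\mu_0nd/4$ edges. The size of a smallest leave changes by $O(1)$ with each activation, so Lemma~\ref{lem:conc} yields (R2).
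\end{proof}

\subsection{Searching the reserve}
We now define an idealised way of looking for triangles in $\cT$. Let $\xi>0$ be a small absolute constant and $\pi_0:=n^{-10}$.

A \emph{search} is a randomised algorithm which is given $G'$ and repeatedly \emph{tests} triples of vertices. Each test succeeds with probability $\pi_0$, independently of the past. The search maintains a \emph{known graph} $B$, which is initially $G'$. A triple is \emph{free} if its vertices are distinct and it contains no edge of $B$. When a test of a free triple succeeds, the triple is \emph{discovered} and its three pairs are added to $B$. Each test \emph{charges} $\pi_0$ to its triple, regarded as unordered. No triple may be charged more than $\xi d/n^2$ in total.

\begin{lemma}[Testing lemma]\label{lem:test}
If $G$ is admissible, then any search can be coupled with $(G,\cT)$ so that whp every discovered triple lies in $\cT$.
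\end{lemma}

\begin{proof}
Let $M:=\lceil2\xi d/(n^2\pi_0)\rceil$, and give each triangle of $\cT$ an independent uniform \emph{stamp} in $[M]$. Reveal $G'$, the degree sequence of $G$ and the activated triangles outside $\cT$. The latter all lie in $G'$. Now $\cT$ ranges over all packings which are edge-disjoint from $G'$ and give $G$ the right degrees. Each has conditional probability proportional to $(1-1/D)^{t(G)}$, where $t(G)$ is the number of triangles in $G$.

To \emph{query} a triple $T$ is to ask whether $T$ lies in $\cT$ and has the smallest stamp not yet asked about for $T$. A positive answer discovers $T$. We will query each triple at most $M/2$ times. Call the history \emph{healthy} if $G$ is typical with conditional probability at least $0.9$, and every vertex lies in at least $d/200$ undiscovered triangles of $\cT$.

\smallskip\noindent\emph{Claim: If the history is healthy and $T$ is free, then a query of $T$ is answered positively with probability at least $cd/(n^2M)$, where $c>0$ is absolute.}\smallskip

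The number $f$ of undiscovered triangles with ordered vertices is determined by the history, and $nd/100\le f\le2nd$. A \emph{switching} takes three vertex-disjoint undiscovered triangles $x_1x_2x_3$, $y_1y_2y_3$, $z_1z_2z_3$ and replaces them by the triples $x_iy_iz_i$, $i\in[3]$. It is allowed if none of the nine new pairs is an edge of $G$. Each new triple receives a stamp not yet asked about, so the result is consistent with the history. If $G$ is typical, then $t(G)$ grows by $O(D)$. So the result is less likely than the original by at most a constant factor.

First let $xy\notin B$, and suppose that $G$ is typical and contains $xy$. Let $x_1x_2x_3$ be the triangle of $\cT$ with $x_1=x$ and $x_2=y$. Since $d^2=o(f)$, there are at least $(f^2/2)(M/2)^3$ allowed switchings. Each outcome arises from at most $(2d)^2fM^3$ of them. So the conditional probability that $G$ is typical and contains $xy$ is $O(d^2/f)=o(1)$.

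Now let $T=xyz$ be free. With conditional probability at least $1/2$, the graph $G$ is typical and contains no pair of $T$. In this case consider the switchings with $(x_1,y_1,z_1)=(x,y,z)$ which give $T$ the queried stamp. All codegrees are $o(d)$, so at least $(d/400)^3(M/2)^2$ of these are allowed. Each outcome arises from at most $f^2M^3$ of them. The claim follows.

We may assume that $\xi\le\min\{c/3,1/200\}$. Then the probability $q$ in the claim is at least $\pi_0$. To test a free triple in a healthy history, we query it with probability $\pi_0/q$, and report success if we obtain a positive answer. All other tests are decided by independent coins. So every test succeeds with conditional probability exactly $\pi_0$.

It remains to show that whp the history stays healthy. The conditional probability that $G$ is not typical is a martingale with mean $o(1)$, so whp it never exceeds $0.1$. The charges to triples at a given vertex sum to at most $\xi d/2$. So whp at most $\xi d$ discovered triples contain any given vertex, and (R1) completes the proof.
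\end{proof}

In particular, whp $B\In G$ at all times. We may therefore stop the search if $B$ has a degree above $2d$ or a codegree above $2D$, and we assume these bounds below.

To \emph{draw} from a set $\cC\In V^3$, we test uniformly random elements of $\cC$ until a test succeeds, and return that element. The result is uniform on $\cC$ and independent of the past. It is discovered if it is free. If $k\ge\log^2n$, then with probability $1-n^{-\omega(1)}$ a sequence of $k$ draws charges at most $12k/|\cC|$ to each triple. By making a Poisson number of draws, we can also draw a Poisson process.

Finally, let $L\In B$. A part of the search \emph{turns $L$ into $L'$} if $L'$ is the leave of a triangle packing of the graph formed by $L$ and the triples discovered during that part. If $L$ is divisible, then so is $L'$.

\section{Rearranging random triangles}\label{sec:entropy}

Let $U\In V$ with $u:=|U|\ge n/(2\log n)$. Let $V_1,V_2,V_3$ be disjoint copies of $V,V,U$, and put $n_i:=|V_i|$ and $N:=n_1n_2n_3$. The elements of these \emph{classes} are \emph{labels}. Each label has an \emph{image} in $V$. A \emph{point} is an element of $V_1\times V_2\times V_3$, which we regard as a triangle on its three labels. The results of this section also hold with the classes permuted.

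Fix a graph $B$ on $V$ with $\Delta(B)\le n^{0.71}$. A member of a list of points is \emph{spoilt} if its image has a repeated vertex, contains an edge of $B$, or shares a pair with the image of another member. The \emph{graph of the list} is the union of its unspoilt points. It is a tripartite graph on the labels, and the unspoilt points decompose it.

\subsection{Replacing a vertex}
Our first lemma finds a decomposition which avoids most of the original triangles. It is important that it applies at every label, however $B$ is placed.

\begin{lemma}[Replacement lemma]\label{lem:replace}
Let $1/n\ll1/\Lambda\ll1$ and $k:=\lceil\sqrt{\Lambda N}/n_1\rceil$. Let the list $\cW$ contain $k$ points $(x,a,b)$ for each $x\in V_1$, where all labels $a\in V_2$ and $b\in V_3$ are independent and uniform. Then the graph $A$ of $\cW$ has a random triangle decomposition $\cD$ such that each entry of $\cW$ is spoilt or lies in $\cD$ with probability at most $8/\log\Lambda$.
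\end{lemma}

\begin{proof}
Put $t:=kn_1$ and $\Lambda':=kt/(n_2n_3)=t^2/N\ge\Lambda$. Each entry is spoilt with probability at most $n^{-1/4}$. The expected number of other entries with which its image shares a pair is also at most $n^{-1/4}$. Let $Z$ record the positions and labels of the spoilt entries. By~\eqref{eq:list}, $H(Z)=o(t)$.

The number of possibilities for $A$ is at most $(\eul n_2/k)^t(\eul n_3/k)^t(\eul n_2n_3/t)^t$, while $H(\cW)=t\log(n_2n_3)$. Let $\cW_x$ be the list of the $k$ entries at $x$. Then
\begin{equation}\label{eq:average}
\sum_{x\in V_1}H(\cW_x\mid A,Z)\ge H(\cW)-H(A)-H(Z)\ge t\log(k\Lambda')-(3+o(1))t.
\end{equation}

We next show that the summands are nearly equal. Given $x,x'\in V_1$, define $(\tilde A,\tilde Z)$ like $(A,Z)$, but with the images of the labels $x$ and $x'$ interchanged. By symmetry,
$$H(\cW_{x'}\mid A,Z)=H(\cW_x\mid\tilde A,\tilde Z).$$
Let $Y$ record the entries which are spoilt under exactly one of the two definitions. Under one of the definitions, such an entry is a spoilt entry at $x$ or $x'$, or shares a pair with an entry at $x$ or $x'$. Hence $\ex|Y|=O(kn^{-1/4})$ and $H(Y)=o(k)$. The triples $(A,Z,Y)$ and $(\tilde A,\tilde Z,Y)$ determine each other, so the summands for $x$ and $x'$ differ by $o(k)$. Thus~\eqref{eq:average} gives, for every $x\in V_1$,
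\begin{equation}\label{eq:lower}
H(\cW_x\mid A,Z)\ge k\log(k\Lambda')-4k.
\end{equation}

Let $\cW'$ be a conditionally independent copy of $\cW$ given $(A,Z)$. Its unspoilt points form a decomposition $\cD$ of $A$. Fix $x$, and let $R$ be the number of entries at $x$ which are spoilt or lie in $\cD$. Let $Q$ be the maximum of $k$ and the number of triangles of $A$ containing $x$. Then $\ex Q\le2k+tk^2/(n_2n_3)=2k+k\Lambda'$.

Given $A$, $Z$ and $\cW'$, we can describe $\cW_x$ by first saying which entries are counted by $R$. Each of these has at most $k$ possible values, and each other entry has at most $Q$. Since $\log(Q/k)\le\log\Lambda'+Q/(k\Lambda')$, we obtain
$$H(\cW_x\mid A,Z)=H(\cW_x\mid A,Z,\cW')\le k\log2+k\log k+(k-\ex R)\log\Lambda'+3k.$$
Together with~\eqref{eq:lower}, this gives $\ex R\le8k/\log\Lambda$. The entries at $x$ are exchangeable, so the lemma follows.
\end{proof}

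\subsection{Absorbing hexagons}
To find decompositions which contain prescribed triangles, we use the following deterministic fact.

\begin{lemma}\label{lem:flat}
Let $1/\tau\ll1/\Lambda\ll\eta\ll\gamma$. Suppose that a graph $A$ has $3\tau$ edges and at most $(1+\eta)\tau\Lambda$ triangles, and that $\log\Phi(A)\ge\tau(\log\Lambda-2-\eta)$. Then at least $(1-\gamma)\tau\Lambda$ triangles $Q$ of $A$ satisfy $\Phi(A-Q)\ge\Phi(A)/(4\Lambda)$.
\end{lemma}

\begin{proof}
List the triangles of a uniformly random decomposition in uniformly random order as $T_1,\dots,T_\tau$. For $0\le j<\tau$, put $h_j:=H(T_{j+1}\mid T_1,\dots,T_j)$ and $x_j:=1-j/\tau$. Then $h_j\le h_0$, and
$$\sum_jh_j=\log\Phi(A)+\log\tau!\ge\tau(\log(\tau\Lambda)-3-\eta).$$
A triangle outside the decomposition has its edges in three different $T_i$. So the expected number of triangles which are edge-disjoint from $T_1,\dots,T_j$ is at most $(1+\eta)\tau\Lambda x_j^3+\tau x_j$. By Jensen's inequality,
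$$h_j\le g_j:=\log(\tau\Lambda x_j^3)+\eta+\log\big(1+1/(\Lambda x_j^2)\big).$$
We have $\sum_j\log x_j=-\tau+O(\log\tau)$ and $\int_0^\infty\log(1+1/(\Lambda x^2))\,dx=\pi/\sqrt\Lambda$. Hence $\sum_j(g_j-h_j)\le3\eta\tau$. So some $j\le\sqrt\eta\tau$ has $g_j-h_j\le3\sqrt\eta$, and therefore
$$H(T_1)\ge h_j\ge\log(\tau\Lambda)-7\sqrt\eta.$$

It follows that the number $P$ of triangles of $A$ is $(1\pm7\sqrt\eta)\tau\Lambda$. By Pinsker's inequality, $T_1$ is within total variation distance $2\eta^{1/4}$ of a uniform triangle. So all but $4\eta^{1/4}P$ triangles $Q$ have $\pr(T_1=Q)\ge1/(2P)$. Since $\pr(T_1=Q)=\Phi(A-Q)/(\tau\Phi(A))$, we are done.
\end{proof}

A \emph{flower} is a sequence of labels $v_0,\dots,v_5$ with $v_0,v_3\in V_1$, $v_1,v_4\in V_2$ and $v_2,v_5\in V_3$. Its \emph{petals} are the points $v_0v_1v_2$, $v_2v_3v_4$ and $v_4v_5v_0$. Its \emph{centre} is $v_0v_2v_4$, and its \emph{closing edge} is $v_5v_0$. A \emph{flower in a list} is an ordered triple of different members which are the petals of a flower.

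Consider a family of random labels $w_j$, where $w_j$ lies in a prescribed class $V_{c(j)}$. We call it \emph{$K$-spread} if, for every index set $I$ and all labels $\nu_j$,
$$\pr(w_j=\nu_j\text{ for all }j\in I)\le\prod_{j\in I}K/n_{c(j)}.$$

\begin{lemma}[Shortcut lemma]\label{lem:short}
Let $1/n\ll\theta\ll1/\Lambda\ll\delta,1/K$ and $t:=\sqrt{\Lambda N}$. Let $\Pi$ be a Poisson process of points with intensity $t/N$. Consider $m\le\theta t$ random flowers whose $6m$ labels are $K$-spread conditional on $\Pi$. Let $\Pi^+$ consist of $\Pi$ and all their petals, and let $A$ be its graph. Then $A$ has a random triangle decomposition $\cD$ such that, in expectation, all but at most $\delta m$ of the flowers satisfy the following.
\begin{enumerate}[label={\rm(S\arabic*)}]
\item The petals are unspoilt and the centre lies in $\cD$.
\item The triangle of $\cD$ containing the closing edge has its other two edges in members of $\Pi$.
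\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $m\ge1$. Choose $1/\Lambda\ll\eta\ll\gamma\ll\delta,1/K$. We call the given flowers, their petals and their edges \emph{planted}.

We begin with a first moment count of triangles in the multigraph formed by $\Pi^+$. In each case we condition on $\Pi$, sum over the labels and use spreadness. For $j\in[3]$, the expected number of triangles with exactly $j$ planted edges, all from different flowers, is $O_K((m/t)^jt\Lambda)$. The expected number with exactly two edges from one flower is $O_K(mt/u^2)=o(m)$. Each flower contains $O(1)$ triangles, and with probability $1-o(1)$ only the petal contains its closing edge.

A flower which satisfies (S1) but not (S2) has its closing edge in a triangle, other than its petal, with a second planted edge. So the expected number of such flowers is $O_K(\Lambda m^2/t)+o(m)\le\delta m/4$.

\smallskip\noindent\emph{Claim: With probability at least $1-\delta/4$, the following hold.}
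\begin{enumerate}[label={\rm(G\arabic*)}]
\item \emph{$\Pi^+$ has $(1\pm4\theta)t$ unspoilt members.}
\item \emph{There are at most $(1+\eta/4)t\Lambda$ flowers in $\Pi^+$.}
\item \emph{$\log\Phi(A)\ge t(\log\Lambda-2-\eta/4)$.}
\end{enumerate}

Whp $|\Pi|=(1+o(1))t$. In expectation, $O(tn^{-1/4})$ members of $\Pi$ are spoilt in $\Pi^+$. This gives (G1) whp.

The number of flowers in $\Pi$ has mean $N^2(t/N)^3=t\Lambda$. Its variance is $O(t\Lambda^2)$, since each point lies in $O(\Lambda)$ flowers in expectation and two petals determine the centre. By the count above, the expected number of flowers in $\Pi^+$ with a planted petal is $O_K(m\Lambda)$. So (G2) fails with probability $O_K(\theta/\eta)+o(1)$.

For (G3), consider $\tau$ independent uniform points. There are at most $N^{2\tau}/\tau!^3$ graphs with $\tau$ edges between each pair of classes. The points decompose a given such graph $A'$ with probability $\Phi(A')\tau!/N^\tau$. So they decompose some graph with at most $y$ decompositions with probability at most $y(\eul^2N/\tau^2)^\tau$. We condition on $|\Pi|$ and take a union bound over the $\eul^{o(t)}$ sublists obtained by deleting at most $tn^{-1/5}$ members. This shows that whp the unspoilt members of $\Pi$ form a graph $A'$ with $\log\Phi(A')\ge t(\log\Lambda-2-\eta/4)$. Since $\Phi(A)\ge\Phi(A')$, the claim follows.

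\smallskip
Now let $A_0:=A$, and process the planted flowers in order. We \emph{accept} the $j$th flower if its petals are unspoilt and its centre $Q$ is a triangle of $A_{j-1}$ with $\Phi(A_{j-1}-Q)\ge\Phi(A_{j-1})/(4\Lambda)$. In that case let $A_j:=A_{j-1}-Q$, and otherwise let $A_j:=A_{j-1}$. Let $\cD$ consist of the accepted centres and a decomposition of $A_m$. Then the accepted flowers satisfy (S1).

Fix a list $\Pi^+$ satisfying (G1)--(G3), and run this procedure on any sequence of $m$ flowers in $\Pi^+$. Every triangle of $A$ is a member of $\Pi^+$ or the centre of a flower with unspoilt petals. Also, $\log\Phi(A_j)\ge\log\Phi(A)-m\log(4\Lambda)$. So Lemma~\ref{lem:flat} applies to each $A_j$, with $\tau=(1\pm5\theta)t$. Hence at each step at least $(1-2\gamma)t\Lambda$ flowers in $\Pi^+$ would be accepted, and at most $3\gamma t\Lambda$ would be rejected. The number of sequences with at least $\delta m/4$ rejections is therefore at most
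$$2^m(2t\Lambda)^m(2\gamma)^{\delta m/4}.$$

Given $\Pi$, any particular sequence of flowers is planted with probability at most $(K^6/N^2)^m$. We apply~\eqref{eq:mecke} with $s=3m$, and recall that $N^2(t/N)^3=t\Lambda$. It follows that (G1)--(G3) hold and at least $\delta m/4$ flowers are rejected with probability at most
$$\Big(\frac{K^6}{t\Lambda}\Big)^m\,2^m(2t\Lambda)^m(2\gamma)^{\delta m/4}\le\delta/4.$$
So the expected number of rejected flowers is at most $3\delta m/4$.
\end{proof}

Both lemmas will be used to replace a path by a new path of length two. The next observation shows that the new middle labels are spread.

\begin{prop}\label{prop:cherry}
Consider a random list of points in which each label of $V_1$ occurs at most $\ell$ times. Suppose that, given the $V_1$-labels, all other labels are independent and uniform. Let $(\nu_j,a_j,b_j)$, $j\in[s]$, be points such that the $2s$ pairs $\nu_ja_j$, $\nu_jb_j$ are distinct. Then all these pairs are edges of members of the list with probability at most $(\ell^2/(n_2n_3))^s$.
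\end{prop}

\begin{proof}
For each pair there are at most $\ell$ ways to choose a member containing it. A consistent choice prescribes $s$ different $V_2$-labels of the list and $s$ different $V_3$-labels.
\end{proof}

For the process $\Pi$ in Lemma~\ref{lem:short}, whp every label of $V_i$ occurs at most $3t/n_i$ times, for each $i$. We then call $\Pi$ \emph{balanced}. The probability that $\Pi$ is balanced and contains the pairs in Proposition~\ref{prop:cherry} is at most $(9\Lambda/n_1)^s$, and similarly for the other classes.

\section{Reducing the leave}\label{sec:reduction}

\begin{lemma}[Reduction lemma]\label{lem:reduce}
Let $1/n\ll\theta\ll\alpha$. Let $U\In V$ with $u:=|U|\ge n/(2\log n)$, and let $n^{0.4}\le\Delta\le\theta u^{3/2}/n$. Suppose that $L\In B$ is divisible, $\Delta(L)\le\Delta$ and $|L|\le\theta u\Delta$. Then the search can be continued so that
\begin{enumerate}[label={\rm(\roman*)}]
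\item each triple meeting $U$ is charged at most $1/(\theta n\sqrt u)$, and no other triple is charged;
\item with probability at least $1/2$, it turns $L$ into a graph $L'$ with $|L'|\le\alpha|L|$ and $\Delta(L')\le20\Delta$.
\end{enumerate}
\end{lemma}

The proof has four steps. We first arrange $L$ into closed trails which run cyclically through $V_1,V_2,V_3$. Next we make every second label random, and then we replace the other labels by Lemma~\ref{lem:replace}. Finally we halve the trails repeatedly by Lemma~\ref{lem:short}. Whenever a local operation fails, we pretend that it succeeded and pay for this at the end.

\begin{proof}
We may assume that $L$ is not empty. Choose constants with
$$\theta\ll1/\Lambda_r\ll\dots\ll1/\Lambda_1\ll1/\Lambda_0\ll\delta\ll1/r\ll\alpha.$$
We use the notation of Section~\ref{sec:entropy}. To draw a point means to draw its image.

The edges of $L$ and of discovered triples are \emph{real}. We also create \emph{virtual} edges, each of which is a new object even if it is parallel to an existing edge. If we use a drawn triple which was not discovered, then its three edges are virtual. At any time, each edge is \emph{active}, is \emph{abandoned}, or belongs to exactly one triangle which we call a \emph{block}. A discovered triple is a block until we use it.

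At the end we discard all blocks containing a virtual edge. We let $L'$ consist of the real edges outside the remaining blocks. Then $L$ has been turned into $L'$, and
\begin{equation}\label{eq:account}
|L'|\le\#\{\text{active edges}\}+\#\{\text{abandoned edges}\}+2\#\{\text{virtual edges}\}.
\end{equation}

A \emph{tour} is a directed closed trail whose positions carry labels from $V_1,V_2,V_3,V_1,\dots$ in cyclic order, the image of each label being the vertex at that position.

Several events below fail with probability $o(1)$, and in that case we give up. In particular, whp all draws together satisfy (i) and form a graph of maximum degree at most $n^{0.6}$. So the known graph always has maximum degree at most $n^{0.71}$.

\medskip\noindent\textbf{Step 1: Forming tours.}
For every $x\in V$, draw $\lceil\Delta\rceil$ triples from $\{x\}\times U^2$. Make the edges of the first $\deg_L(x)/2$ of these active, as well as the edges of $L$. Each used triple $(x,s,s')$ has an edge $ss'$. These edges form a multigraph $R$ on $U$ with $|R|=|L|$.

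Decompose $R$ into directed trails $P_1,\dots,P_q$ so that each vertex starts at most one trail and ends at most one. For this, use an Euler tour in each component with even degrees, and pair up the odd vertices in the other components. Note that $q\le\min\{u,|L|\}$.

For each $j\in\mathbb Z_q$ we join the start $s$ of $P_{j+1}$ to the end $s'$ of $P_j$ by a \emph{chain}, that is, by three triangles $(s,z,p_1)$, $(z,z',p_2)$, $(s',z',p_3)$ in $U$. To find the chains, draw a common pool of $\lceil u^{5/2}/n\rceil$ triples from $U^3$. For each chain, also draw $\lceil n^{0.3}\rceil$ triples from each of $\{s\}\times U^2$ and $\{s'\}\times U^2$. A \emph{candidate} consists of one triple from each of these three sources, fitting together as above.

A given chain has $n^{0.1+o(1)}$ candidates in expectation, and whp it has at least one. The expected number of its candidates with an undiscovered triple is at most $n^{-0.1}$. The same bound holds for its candidates whose middle triple belongs to a candidate for another chain. If there is a candidate and none of the last kind, choose one without looking at $p_2$. Otherwise create a virtual chain with uniformly random inner vertices. Make all edges of the chains active.

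Each chain splits into a \emph{short path} $szz's'$ and a \emph{long path} of length six. The trails $P_j$ and the long paths form one closed trail in $U$. Its length $|L|+6q$ is a multiple of three, so we can label it as a tour.

Next, orient $L$ so that in-degrees equal out-degrees, and let each of its edges go from $V_1$ to $V_2$. For a used triple $(x,s,s')$, with $ss'$ directed from $s$ to $s'$ in $R$, take edges from $x\in V_2$ to $s\in V_3$ and from $s'\in V_3$ to $x\in V_1$. Let each short path run from $s\in V_3$ through $z\in V_1$ and $z'\in V_2$ to $s'\in V_3$. Every label now has equal in-degree and out-degree: the short paths cancel the surplus at the ends of the trails $P_j$. So these edges split into tours as well.

There are at most $13|L|$ active edges, and in expectation $o(|L|)$ of them are virtual. Since $|L|/u\le\theta\Delta$ and $\Delta\ge n^{0.4}$, whp every vertex lies in at most $3\Delta$ active edges. From now on we condition on the outcome of Step~1.

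\medskip\noindent\textbf{The order of the draws.}
The sets from which we draw in Steps 2--4 do not depend on any outcome. We make these draws in reverse order: first for stages $r,\dots,1$ of Step~4, then for Step~3, and last for Step~2. When we apply a lemma of Section~\ref{sec:entropy} to a list, we condition on the draws made before it, and we include in $B$ the known graph at the time it was drawn. Then every unspoilt drawn point has been discovered. The purpose of this order is that $B$ does not depend on the draws for earlier operations.

\medskip\noindent\textbf{Step 2: Creating random labels.}
We describe the operation for edges from $V_1$ to $V_2$. The other two kinds are treated in the same way, with their own draws.

Draw Poisson processes $\Pi,\Pi'$ of points, each with intensity $\lambda:=\sqrt{\Lambda_0/N}$. An \emph{option} for a real active edge $xy$ is a pair $(x,a,w)\in\Pi$, $(b,y,w)\in\Pi'$. Suppose that $xy$ has an option, and that none of its options shares a point with an option for another edge. Choose an option without looking at $a$ or $b$. Make $xy,xw,yw$ a block, and replace $xy$ in its tour by the path $xawby$. In all other cases $xy$ \emph{fails}. We then abandon it and replace it by a virtual path $xawby$ with uniformly random inner labels.

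A real edge has no option with probability at most $\eul^{-\Lambda_0/2}$. The expected number of its options which share a point with an option for another edge is at most $\Lambda_0\cdot6\Delta\lambda n\le6\theta\Lambda_0^{3/2}$. The expected number with an undiscovered point is $o(1)$. So with probability at least $1-\delta$, the edge does not fail and its new edges are real.

Call the positions of $a$ and $b$ \emph{tips}, and all other positions \emph{roots}. Tips and roots alternate along each tour. The labels of the roots are determined without looking at the tips. Given them, the tips are independent and uniform in their classes, and independent of the draws for Steps 3 and~4.

By~\eqref{eq:mecke}, the probability that a given vertex is the image of at least $s$ of the labels $w$ is at most
\begin{equation}\label{eq:tail}
\big(O(|L|/(us))\big)^s.
\end{equation}
Here and in later uses of~\eqref{eq:tail}, the implicit constant may depend on $\Lambda_r$. We always take $s:=\lceil\sqrt\theta\Delta\rceil$, so that the bound is $n^{-\omega(1)}$. In particular, whp each label is carried by at most $2\Delta$ roots.

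\medskip\noindent\textbf{Step 3: Replacing the roots.}
We describe the operation for roots in $V_1$. The other classes are treated in the same way, with their own draws.

Let $k:=\lceil\sqrt{\Lambda_0N}/n_1\rceil\ge2\Delta$, and draw $k$ points from $\{x\}\times V_2\times V_3$ for each $x\in V_1$. Consider a root labelled $x$, with neighbouring tips $a\in V_2$ and $b\in V_3$. Its two active edges and a new virtual edge $ab$ form a \emph{planted} point $(x,a,b)$. Put this in the place of one of the drawn points at $x$. Condition on the displaced points and add their pairs to $B$. No tip is adjacent to two roots in $V_1$, so the resulting list has exactly the distribution in Lemma~\ref{lem:replace}.

Let $\cD$ be given by that lemma. Its triangles become blocks, in place of the unspoilt points. The active edges of spoilt planted points are abandoned. The root \emph{succeeds} if its planted point is unspoilt and the triangle $(v,a,b)$ of $\cD$ has its other two edges in drawn points. In that case we delete $ab$, and the tour runs along the real edges $bv$ and $va$ instead. Otherwise the root \emph{fails}, and the tour runs along two new virtual edges, through a uniformly random label of $V_1$.

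Let $m\le26|L|$ be the number of planted points. Suppose that one of them is unspoilt and not in $\cD$, but its root fails. Then $v\ne x$, some planted point at $v$ contains one of $a,b$, and some point at $v$ contains the other. The expected number of such roots is at most $2m^2k/(n_2n_3)\le\delta m$. So in expectation at most $2\delta m$ roots fail.

Each new label is either an independent uniform label or arises as in Proposition~\ref{prop:cherry}, with $\ell=k$. The three drawn lists are independent of each other and of the tips. Hence all labels of the tours are now $K_1$-spread, conditional on the draws for Step~4, where $K_1:=2\Lambda_0+1$.

\medskip\noindent\textbf{Step 4: Shortening the tours.}
At the start of stage $i\in[r]$, the labels of the tours will be $K_i$-spread conditional on the draws for stages $i,\dots,r$. Here $K_i$ depends only on $\Lambda_0,\dots,\Lambda_{i-1}$.

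In a tour of length $3\ell$, take $\lfloor\ell/2\rfloor$ paths $v_0\dots v_5$ with $v_0\in V_1$ and with disjoint sets of positions. Add the virtual edges $v_0v_2$, $v_2v_4$, $v_4v_0$ and $v_5v_0$ to each path. This produces the petals of a flower. Draw a Poisson process $\Pi$ of intensity $\sqrt{\Lambda_i/N}$. There are at most $9|L|\le\theta\sqrt N$ flowers, so Lemma~\ref{lem:short} applies.

As before, the triangles of $\cD$ become blocks, and the active edges of spoilt petals are abandoned. A flower \emph{succeeds} if it satisfies (S1) and (S2) and $\Pi$ is balanced. We then delete its four virtual edges. The block on the closing edge leaves a real path $v_0yv_5$ with $y\in V_2$, which replaces $v_0\dots v_5$ in the tour. Otherwise the flower \emph{fails}, and we use a virtual path $v_0yv_5$ with uniformly random $y\in V_2$. In expectation at most a $2\delta$-fraction of the flowers fail.

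To check spreadness, prescribe some of the old and new labels. Sum over the labels $v_0,v_5$ of each flower whose new label $y$ is prescribed. Apply spreadness given $\Pi$, and then Proposition~\ref{prop:cherry} to $\Pi$. This shows that we can take $K_{i+1}:=K_i^2(9\Lambda_i+1)$.

In each stage, a tour of length $3\ell$ becomes one of length $3\lceil\ell/2\rceil$. After stage $r$, we make each tour of length three a block. At most $2^{1-r}\cdot52|L|$ edges remain active.

\medskip\noindent\textbf{The size of $L'$.}
Each failure, and each use of an undiscovered triple, accounts for $O(1)$ abandoned or virtual edges. So by~\eqref{eq:account}, the expected size of $L'$ is $O((2^{-r}+r\delta)|L|)\le\alpha|L|/4$. By Markov's inequality, $|L'|\le\alpha|L|$ with probability at least $3/4-o(1)$.

\medskip\noindent\textbf{The degrees of $L'$.}
Call an edge \emph{marked} if it is virtual or was ever active. Let $a(v)$ be the number of marked edges at a vertex $v$. Let $b(v)$ be the number of blocks containing $v$ whose only marked edge is opposite $v$. Then $\deg_{L'}(v)\le2a(v)+2b(v)$.

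Each active edge at $v$ after Step~1 accounts for at most three marked edges at that position, namely itself and two edges from Step~2. These contribute at most $9\Delta$ to $a(v)$. Every position created later meets $O(r)$ marked edges. By spreadness, the bound~\eqref{eq:tail} holds for the number of such positions with image $v$ in each step or stage.

A block counted by $b(v)$ either comes from Step~2, with $v$ the image of $w$, or lies in one of the decompositions $\cD$. In the second case it consists of a planted edge and two edges of drawn points. These blocks are edge-disjoint, so Proposition~\ref{prop:cherry} and spreadness give~\eqref{eq:tail} for their number as well. (For Step~3, note that whp the drawn list can be embedded in a balanced Poisson process of twice its density. So the proposition applies to all three classes.)

Hence whp $\Delta(L')\le18\Delta+O(r^2\sqrt\theta\Delta)\le20\Delta$.
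\end{proof}

\section{Reducing the degrees}\label{sec:degree}

The Reduction lemma may increase the maximum degree of the leave. From time to time we repair this, by covering most edges at the few vertices of large degree.

\begin{lemma}[Degree lemma]\label{lem:degree}
Let $n^{-0.02}\le\mu\le\mu_0$ and $\beta:=\mu^{1/10}+10\sqrt{\log(1/\mu)/D}$. Suppose that $L\In B$ and $|L|\le\mu nd$. Then the search can be continued, charging each triple at most $50\beta d/n^2$, so that with probability $1-n^{-\omega(1)}$ it turns $L$ into a graph $L'$ with
$$\Delta(L')\le10\mu^{1/3}d\qquad\text{and}\qquad|L'|\le20\mu^{2/3}nd.$$
\end{lemma}

\begin{proof}
Put $\Delta:=\mu^{1/3}d$, $k:=\lceil\beta d\rceil$, $w:=100\log(1/\mu)$ and $\ell:=\beta^2D/w\ge1$. Note that $\beta\le1$ and $D=o(\Delta)$. Let $S$ be the set of vertices of degree more than $\Delta$ in $L$, so that $h:=|S|\le2\mu^{2/3}n$.

All codegrees are at most $2D$. By counting paths of length two, every subgraph of $L[S]$ has a vertex of degree at most $\sqrt{2Dh}+1\le2\Delta+1$. So we can assign each edge of $L$ which meets $S$ to one of its ends in $S$, such that each $x\in S$ lies in at most $2\Delta+1$ edges not assigned to it.

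For each $x\in S$, draw $k$ triples from $\{x\}\times V^2$. With the required probability, at least $k/2$ are discovered. Add the edges of the discovered triples to the leave, and assign the two edges at $x$ to $x$. Let $F_x$ be the set of other ends of the edges assigned to $x$. Split $F_x$ into two sets of equal size $f$, ignoring one vertex if necessary. Then $k/3\le f\le d$.

Call a pair \emph{popular} if it lies in more than $\ell$ of the sets $F_x$. Any two of these sets share at most $2D$ vertices. So the number of popular pairs in one $F_x$ is at most
$$4hD^2/\ell\le8\mu^{2/3}wd^2/\beta^2\le\Delta k/100.$$

Now consider each $x\in S$ in turn, and each pair $yz$ which joins the two halves of $F_x$. Skip the pair if it is popular or lies in the current known graph. Otherwise test each free triple $yzv$ repeatedly, charging it at most $w/(kn)$, until one is discovered. This happens with conditional probability at least $w/(4k)$, and we then call $yz$ a \emph{link} for $x$. At most $\Delta k/100+2Df$ pairs are skipped for $x$. The draws and these tests charge each triple at most $36k/n^2+3\ell w/(kn)\le50\beta d/n^2$.

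We claim that the links for $x$ contain a matching of size at least $f-\lceil\Delta\rceil$. If not, then by K\"onig's theorem there are subsets of the two halves, with sizes summing to $f+\lceil\Delta\rceil$, which are joined by no link. Let $a\ge\Delta$ be the smaller size. Given $a$, there are at most $2(\eul f/\Delta)^{2a}\le\mu^{-a}$ choices for the two sets. At least $af/4$ pairs between them are not skipped. So they are joined by no link with probability at most $\exp(-afw/(16k))\le\mu^{2a}$. Summing over $a$ and $x$ proves the claim.

For each link $yz$ of this matching, with discovered triple $yzv$, we use the triangle $xyz$. This replaces $xy$ and $xz$ in the leave by $yv$ and $zv$. It does not change the size of the leave or the degrees of $y$ and $z$. So the final leave $L'$ satisfies $|L'|\le|L|+3hk\le20\mu^{2/3}nd$.

At most $2\Delta+3$ edges assigned to any $x\in S$ remain. It remains to bound the edges which a vertex $v$ has gained. The expected number of draws at other vertices which contain $v$ is at most $2hk/n\le\Delta/10$. The tests in which $v$ is the third vertex have total probability at most $hd^2w/(kn)\le\Delta/10$. By Chernoff's bound, every vertex gains at most $\Delta$ edges in these ways. Hence $\Delta(L')\le10\Delta$.
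\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Admissible random graphs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha:=\eul^{-20000}$, and let $\theta$ be suitable for Lemma~\ref{lem:reduce}. We may assume that $\mu_0\ll\theta,\xi$. Take a packing of $G'$ with a smallest leave, and remove the triangles which meet $J$. By (R2), whp this gives a packing of $G'-J$ whose leave $L$ is divisible and has at most $\mu_0nd$ edges.

We describe a search which whp turns $L$ into the empty graph. This suffices: by Lemma~\ref{lem:test}, whp the discovered triples lie in $\cT$, and the other members of $\cT$ cover the rest of $G-J$.

Let $\mu_i:=\mu_0^{2^i}$, and let $i^*$ be the first index with $\mu_{i^*}\le n^{-0.01}$. The search runs in \emph{epochs} $i=0,\dots,i^*$. At the start of epoch $i$ we will have $|L|\le\mu_ind$. We first apply Lemma~\ref{lem:degree} with $\mu=\mu_i$. Then we perform $r_i$ \emph{rounds}, where
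$$r_i:=\lceil10^{-4}\log(1/\mu_i)\rceil\quad\text{for }i<i^*,\qquad r_{i^*}:=\lceil10^{-4}\log n\rceil.$$
Each round will shrink $|L|$ by the factor $\alpha$. After $j$ rounds we will have $\Delta(L)\le\Delta_j:=10\cdot40^j\mu_i^{1/3}d$. Note that $n^{0.49}\le\Delta_j\le\mu_i^{1/4}d$ for all $j\le r_i$. Since $\alpha^{r_i}\le\mu_i^2$ and $\alpha^{r_{i^*}}\le n^{-2}$, each epoch ends as required for the next, and the last one ends with $L$ empty.

\medskip\noindent\emph{One round.}
Fix a partition of $V$ into $g:=\lfloor\log n\rfloor$ sets of nearly equal size. Call epoch $i$ \emph{wide} if $\mu_i\ge\log^{-12}n$, and \emph{narrow} otherwise. Put $u_0:=n$ in a wide epoch and $u_0:=n/(2\log n)$ in a narrow one. In both cases,
$$|L|\le20\mu_i^{2/3}nd\le\theta u_0\Delta_j/4.$$
Let $\Delta^*:=\theta u_0^{3/2}/n$, $\kappa:=\lceil2\Delta_j/\Delta^*\rceil$ and $\Delta:=2\Delta_j/\kappa$. Then $n^{0.4}\le\Delta\le\Delta^*$.

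Decompose $L$ into cycles. Among any three integers, some non-empty subset has sum divisible by three. So the cycles can be grouped into divisible bundles of at most three cycles each. Assign the bundles to $\kappa$ \emph{parts} independently at random. By Chernoff's bound, there is an assignment in which every part has maximum degree at most $\Delta$ and at most $\theta u_0\Delta$ edges.

Apply Lemma~\ref{lem:reduce} to each part, repeating the attempt until it succeeds. Triples discovered in an unsuccessful attempt are simply kept in the packing. In a wide epoch we take $U:=V$. In narrow epochs, successive attempts run cyclically through the $g$ sets of the partition. The new leave has at most $\alpha|L|$ edges and maximum degree at most $20\kappa\Delta=\Delta_{j+1}$, as required.

\medskip\noindent\emph{The charges.}
The applications of Lemma~\ref{lem:degree} charge each triple $O(\mu_0^{1/10}+1/C)\,d/n^2$ in total, as the values of $\log(1/\mu_i)$ grow geometrically.

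The wide epochs have $O(\log\log n)$ rounds altogether. Their total number of parts is at most
$$\sum_{i\text{ wide}}r_i\big(1+2\mu_i^{1/4}\sqrt D/\theta\big)\le\mu_0^{1/5}\sqrt D.$$
The narrow epochs have at most $\log n$ rounds altogether, and in them $\mu_i^{1/4}\le\log^{-3}n$. Their total number of parts is at most
$$\sum_{i\text{ narrow}}r_i\big(1+O(\mu_i^{1/4}\sqrt D\log^{3/2}n/\theta)\big)\le\log n+\sqrt D.$$
Each attempt succeeds with conditional probability at least $1/2$. So whp the numbers of attempts are at most three times these bounds.

Recall that $d/n^2=\sqrt D\,n^{-3/2}$. The wide attempts therefore charge each triple at most $3\mu_0^{1/5}\theta^{-1}d/n^2$. A triple meets at most three sets of the partition, and each set is used $O(1+\sqrt D/\log n)$ times. So the narrow attempts charge each triple at most
$$O\Big(1+\frac{\sqrt D}{\log n}\Big)\frac{\sqrt{\log n}}{\theta n^{3/2}}=O\Big(\frac1C+\frac1{\sqrt{\log n}}\Big)\frac{d}{\theta n^2}.$$
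The sum of all these charges is less than $\xi d/n^2$. So whp the search is completed within its budget.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:reg} and~\ref{thm:bin}}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
By Theorem~\ref{thm:DKP}, we may assume that $d\le n^{0.7}$. The graph $G:=G_{n,d}$ is divisible, and hence so is $G'$. By Theorem~\ref{thm:main} with $J:=\emptyset$, it suffices to show that whp $G$ is typical. Theorem~\ref{thm:sandwich} and Chernoff's bound show that whp all codegrees are at least $(1-\eps)D$.

For the upper bound, let $E$ be a graph with at most $2D$ edges and let $vw\notin E$. Given a $d$-regular graph containing $E+vw$, choose an ordered edge $xy\notin E$ and replace $vw,xy$ by $vx,wy$. At least $(1-o(1))nd$ choices give a simple graph, and each outcome arises from at most $d^2$ choices. Hence $\pr(vw\in G\mid E\In G)\le(1+o(1))d/n$.

Let $Y$ be the codegree of a given pair, and let $s:=\lceil\eps D/2\rceil$. It follows that
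$$\ex\big[Y(Y-1)\cdots(Y-s+1)\big]\le((1+o(1))D)^s.$$
Therefore $\pr(Y\ge(1+\eps)D)\le\eul^{-\eps^2D/10}\le n^{-3}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bin}]
By Theorem~\ref{thm:DKP}, we may assume that $p\le n^{-0.3}$. Put $d:=np$. By Chernoff's bound, $G:=G_{n,p}$ is admissible, and whp every set $S$ of at least $n^{0.9}$ vertices spans at least $p|S|^2/4$ edges. A standard second moment calculation shows that whp $(1/2+o(1))n$ vertices have odd degree. These vertices have odd degree in every leave, which gives the lower bound.

Fix such a typical graph $G$. Every edge which lies in no activated triangle belongs to $G'$. Two given vertices are joined by $\Omega(D)$ paths of two such edges in expectation, and this number depends on $O(D^2)$ activations. A set $S$ as above spans $\Omega(|G[S]|)$ such edges in expectation, and this number depends on $O(D|G[S]|)$ activations. By Lemma~\ref{lem:conc} and a union bound, whp any two vertices have a common neighbour in $G'$, and every such $S$ spans $\Omega(p|S|^2)$ edges of $G'$.

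The graphs $G$ and $G'$ have the same odd vertices. A maximal matching of $G'$ on these vertices misses fewer than $n^{0.9}$ of them. Pair up the missed vertices, and join each pair by a path of length two in $G'$. Let $J_0$ be the symmetric difference of the matching and these paths. Then $G'-J_0$ has even degrees and $|J_0|\le(1/4+o(1))n$.

Since $|G'-J_0|/n^{3/2}\to\infty$, the graph $G'-J_0$ contains two edge-disjoint $4$-cycles. Adding at most two of them to $J_0$ gives a graph $J$ for which $G'-J$ is divisible. By Theorem~\ref{thm:main}, whp $J$ is the leave of a triangle packing of $G$.
\end{proof}

\end{document}
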